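\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\ff}{\mathsf f}
\newcommand{\mm}{\mathbf m}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title[The sharp H\"older threshold for stationary solutions]{The Sharp H\"older Threshold for Weak Stationary Solutions to the Dissipative Porous Media Equation}
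\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unforced stationary porous media equation with dissipation $\Lambda^\gamma$ on $\T^d$, $d\geq 3$, has nonzero weak solutions in $C^\alpha$ whenever
$$
0<\alpha<\min\{1/3,\,1-\gamma\},
$$
and has none above this threshold. For $\gamma<2/3$ the solutions can be taken in the energy space $H^{\gamma/2}$. The same threshold holds for a general class of non-odd drift operators in the presence of a constant background velocity. The construction moves errors along streamlines onto disjoint screens, where single waves cancel them, and solves the equation exactly in the region where such waves are not available.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Background}
The subject of this paper is the system
\begin{equation}\label{eq:stat}
\begin{cases}
\nabla\cdot(\theta u)+\Lambda^\gamma\theta=0\\
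u=U+T\theta
\end{cases}
\end{equation}
on $\T^d=\R^d/\Z^d$, $d\geq2$. The unknown $\theta$ is real and has zero mean, $\Lambda=(-\Delta)^{1/2}$, $0<\gamma\leq2$, and $U\in\R^d$ is a constant. The operator $T$ is a Fourier multiplier. Its symbol $m:\R^d\setminus\{0\}\to\mathbb C^d$ is smooth and homogeneous of degree $0$, with $m(-\xi)=\overline{m(\xi)}$ and $\xi\cdot m(\xi)=0$. The even part of $m$ is $\re m$.

Our main concern is the stationary active scalar equation, which is the case $U=0$. For general $U$, the function $\theta(x+Ut)$ is a traveling wave of
\begin{equation}\label{eq:evol}
\partial_t\theta+\nabla\cdot(\theta\,T\theta)+\Lambda^\gamma\theta=0.
\end{equation}
The basic example with a non-odd symbol is the incompressible porous media (IPM) equation \cite{CCGO}, where Darcy's law gives
\begin{equation}\label{eq:ipm}
m(\xi)=\frac{\xi_d\,\xi}{|\xi|^2}-e_d .
\end{equation}

Nothing drives \eqref{eq:stat}, and testing with $\theta$ shows that smooth solutions vanish. A nonzero weak solution has to be sustained by energy arriving from arbitrarily small scales, and one would like to know how regular it can be. Two restrictions are expected. If $\theta$ has size $\lambda^{-\alpha}$ at frequency $\lambda$, the energy flux through that frequency is at most $\lambda^{1-3\alpha}$, which suggests Onsager's bound $\alpha\leq1/3$. The nonlinear rate $\lambda^{1-\alpha}$ must also keep up with the damping rate $\lambda^\gamma$, which suggests $\alpha\leq1-\gamma$. The earlier work related to this question falls into three groups.
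\begin{enumerate}
\item[(a)] \emph{Stationary dissipative equations.} For even symbols and $U=0$, Dai and Wu \cite{DW} constructed nonzero solutions of negative regularity. Gismondi \cite{G}, whose paper is our starting point, treated non-odd symbols and reached $\bigcap_{\epsilon}\dot B^{-\epsilon}_{\infty,\infty}\cap L^{2-\epsilon}$. In that class $\theta u$ has to be interpreted as a paraproduct, and \cite{G} records the existence of $L^2$ solutions as an open problem. See \cite{CKL,GRa} for the surface quasi-geostrophic equation, where the solutions again have negative H\"older regularity, and \cite{Luo,CH} for the Navier--Stokes equations.
\item[(b)] \emph{Time dependent active scalars.} Nonunique bounded solutions of inviscid equations with even symbols go back to \cite{CFG,S}. Isett and Vicol \cite{IV} adapted the scheme of De Lellis and Sz\'ekelyhidi \cite{DLS} to obtain H\"older continuous ones, with any exponent below $1/9$ in two dimensions. For the Euler equations the exponent $1/3$ was reached by Isett \cite{I} and, in two dimensions, by Giri and Radu \cite{GiR}. Zhao \cite{Z} carried the latter method over to active scalars, including even symbols. All of these solutions depend on time in an essential way.
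\item[(c)] \emph{Stationary inviscid equations.} Convex integration has produced steady Euler flows that are bounded \cite{CS} or, in three dimensions, H\"older continuous \cite{EPP}. Hitruhin and Lindberg \cite{HL} showed that the relaxation of the planar stationary IPM equation is severely constrained.
\end{enumerate}
We show that for IPM in dimension three and higher, the two restrictions above are the only ones.

\subsection{Main Result}

\begin{definition}[\textbf{Weak solutions}]
A mean-zero function $\theta\in L^2(\T^d)$ is a weak solution of \eqref{eq:stat} if
$$
\int_{\T^d}\theta\,\Lambda^\gamma\psi-\theta\,(U+T\theta)\cdot\nabla\psi\,dx=0\qquad\text{for all }\psi\in C^\infty(\T^d).
$$
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\geq3$, $U=0$ and $0<\gamma<1$, and let $m$ be the IPM symbol \eqref{eq:ipm}. For every $0<\alpha<\min\{1/3,1-\gamma\}$ there is a nonzero weak solution of \eqref{eq:stat} with $\theta,u\in C^\alpha(\T^d)$.
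\end{theorem}

The iteration does not use the particular form of \eqref{eq:ipm}. In \cite{IV,G} the values of $\re m$ are assumed to span $\R^d$. We need this to hold on one hyperplane.

\begin{theorem}\label{thm:drift}
Let $0<\gamma<1$ and $U\neq0$, and suppose that the vectors $\re m(\xi)$ with $\xi\perp U$ span $\R^d$. For every $0<\alpha<\min\{1/3,1-\gamma\}$ there is a nonzero weak solution of \eqref{eq:stat} with $\theta,u\in C^\alpha(\T^d)$.
\end{theorem}

Both ranges are optimal up to the endpoint. The proof of the next statement is a short adaptation of known arguments, namely \cite{CET,CW} for (a) and renormalization as in \cite{DL,AW} for (b).

\begin{theorem}\label{thm:rigid}
For any $d$, $m$, $U$ and $0<\gamma\leq2$, a weak solution of \eqref{eq:stat} vanishes if
\begin{enumerate}
\item[(a)] $\theta\in C^\alpha$ for some positive $\alpha>\min\{1/3,1-\gamma\}$, or
\item[(b)] $\theta\in H^{1/2}$.
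\end{enumerate}
\end{theorem}

\begin{remark}
In particular, for $d\geq3$ the stationary IPM equation has a nonzero H\"older continuous solution if and only if $\gamma<1$. We know of no earlier construction of a nonzero bounded solution of \eqref{eq:stat}.
\end{remark}

\begin{remark}
If $\gamma<2/3$ we may take $\alpha>\gamma/2$, and then $\theta\in H^{\gamma/2}$. Thus the Liouville theorem fails in the energy space, even for continuous solutions. Viewed as a solution of \eqref{eq:evol}, such a $\theta$ dissipates energy at a finite positive rate and yet never decays. It violates the energy inequality, so it is not a Leray--Hopf solution.
\end{remark}

\begin{remark}
We do not treat the endpoint exponent. For the energy space, Theorem \ref{thm:rigid}(b) settles $\gamma\geq1$, and we leave $2/3\leq\gamma<1$ open. The construction does not apply when $d=2$, because there $\xi\perp u$ forces $m(\xi)$ to be parallel to $u$.
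\end{remark}

\subsection{Outline of Paper}
Section \ref{sec:lemmas} collects the tools, including the geometric lemmas and the flux that starts the construction for IPM. Section \ref{sec:scheme} describes the scheme and fixes its data. Section \ref{sec:ind} states the inductive proposition and proves the three theorems. The proposition is proved in Section \ref{sec:proof}.

\section{Background Theory and Technical Lemmas}\label{sec:lemmas}

We write $\|\cdot\|$ for the $L^\infty$ norm and set
$$
\cN(\theta)=\nabla\cdot\big(\theta(U+T\theta)\big)+\Lambda^\gamma\theta .
$$
Except in the proof of Theorem \ref{thm:rigid}, we assume $0<\gamma<1$. An \emph{operator of order zero} is a Fourier multiplier $P$ whose symbol $p$ is smooth away from the origin and homogeneous of degree $0$, with $p(0)=0$. A Littlewood--Paley decomposition gives the standard bounds
\begin{equation}\label{eq:standard}
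\begin{gathered}
\|Pf\|\lesssim|\log\ell|\,\big(\|f\|+\ell\|\nabla f\|\big)\qquad(0<\ell\leq\tfrac12),\\
\|\Lambda^\gamma f\|\lesssim\|f\|^{1-\gamma}\|\nabla f\|^\gamma,\qquad
\|\nabla\Lambda^{\gamma-2}f\|\lesssim\|f\|.
\end{gathered}
\end{equation}
Away from the origin the kernels of $P$ and $\Lambda^\gamma$ are smooth, and their $k$-th derivatives are bounded by $C_k|x|^{-d-1-k}$.

\begin{lemma}[\textbf{Increments in divergence form}]\label{lem:expand}
There is a matrix valued operator $\sA$ of order zero with the following property. Let $f$ and $v=U+Tf$ be $C^1$, let $Z$ be a smooth vector field, and put $z=\nabla\cdot Z$. Then
\begin{equation}\label{eq:expand}
\cN(f+z)-\cN(f)=\nabla\cdot\big(v\cdot\nabla Z-Z\cdot\nabla v+\nabla f\,\sA Z+z\,Tz+\Lambda^\gamma Z\big).
\end{equation}
Moreover, if $f,Tf,\psi,T\psi$ are bounded by a constant and $\psi$ has zero mean, then
\begin{equation}\label{eq:crude}
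\cN(f+\psi)-\cN(f)=\nabla\cdot R\quad\text{with}\quad\|R\|\lesssim\|\psi\|+\|T\psi\|.
\end{equation}
\end{lemma}
\begin{proof}
Since $\nabla\cdot v=0$, we have $v\cdot\nabla z=\nabla\cdot(v\cdot\nabla Z-Z\cdot\nabla v)$. Define
$$
(\sA Z)^{ij}=\Delta^{-1}(\partial_jT^i-\partial_iT^j)\nabla\cdot Z .
$$
This matrix is antisymmetric and $\partial_j(\sA Z)^{ij}=T^iz$. Hence $Tz\cdot\nabla f=\partial_j(\partial_if\,(\sA Z)^{ij})$, which proves \eqref{eq:expand}. For \eqref{eq:crude} take $R=\psi(U+Tf+T\psi)+fT\psi-\nabla\Lambda^{\gamma-2}\psi$.
\end{proof}

Let $f_\ell=\rho_\ell*f$, where $\rho$ is a standard mollifier supported in the unit ball. Put $\omega_f(\ell)=\sup_{|y|\leq\ell}\|f(\cdot+y)-f\|_{L^2}$. The next estimates are those of Constantin, E and Titi \cite{CET}.

\begin{lemma}[\textbf{Commutator}]\label{lem:cet}
For $k\geq0$ the function $r_\ell=(fg)_\ell-f_\ell g_\ell$ satisfies
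$$
|\nabla^kr_\ell(x)|\lesssim\ell^{2-k}\sup_{B(x,\ell)}|\nabla f|\sup_{B(x,\ell)}|\nabla g|,\qquad
\|\nabla^kr_\ell\|_{L^1}\lesssim\ell^{-k}\omega_f(\ell)\,\omega_g(\ell).
$$
\end{lemma}
\begin{proof}
Differentiate the identity
\[
r_\ell(x)=\frac12\iint\rho_\ell(x-y)\rho_\ell(x-y')\big(f(y)-f(y')\big)\big(g(y)-g(y')\big)\,dy\,dy'.\qedhere
\]
\end{proof}

\begin{definition}[\textbf{Functions varying at scale $\ell$}]\label{def:O}
Given $\ell>0$, we write $f=\cO(A)$ if $|\nabla^kf|\leq C_kA\ell^{-k}$ for every $k\geq0$. The plain symbol $O(A)$ refers only to the $L^\infty$ norm.
\end{definition}

The following is a form of the microlocal lemma of Isett and Vicol \cite{IV}.

\begin{lemma}[\textbf{Multipliers acting on waves}]\label{lem:micro}
Let $\ell\leq1\leq\lambda\ell$ and let $a=\cO(1)$ on $\T^d$. Let $\phi$ be a real function on the $\ell$-neighborhood of $\supp a$ with $\nabla\phi=\cO(1)$ and $\frac12\leq|\nabla\phi|\leq2$. For every operator $P$ of order zero and every $n>d$,
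$$
\big\|P(ae^{i\lambda\phi})-p(\nabla\phi)\,ae^{i\lambda\phi}\big\|\lesssim_n(\lambda\ell)^{-1}+\lambda^d(\lambda\ell)^{-n}.
$$
\end{lemma}
\begin{proof}
Let $f=ae^{i\lambda\phi}$. Choose $\beta\in C_c^\infty(\R^d\setminus\{0\})$ equal to $1$ on $\{\frac14\leq|\xi|\leq4\}$. If $\xi\in2\pi\Z^d$ and $\beta(\xi/\lambda)\neq1$, then $|\lambda\nabla\phi-\xi|\gtrsim\lambda+|\xi|$, and integration by parts gives $|\hat f(\xi)|\lesssim((\lambda+|\xi|)\ell)^{-n}$. So the symbol $p(\xi)(1-\beta(\xi/\lambda))$ contributes $O(\lambda^d(\lambda\ell)^{-n})$.

The remaining part of $P$ is convolution with $\lambda^dK(\lambda y)$, where $K$ is a Schwartz function. We have
$$
|f(x-y)-f(x)e^{-i\lambda\nabla\phi(x)\cdot y}|\lesssim(|y|+\lambda|y|^2)/\ell .
$$
This is Taylor's formula for $|y|\leq\ell$, and it is trivial otherwise. Integrating against the kernel finishes the proof.
\end{proof}

A wave with wave vector $\xi$ produces a mean flux in the direction $\re m(\xi)$. It can be stationary in a flow of velocity $v$ only if $\xi\perp v$. This motivates the next definition.

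\begin{definition}[\textbf{Admissible sets}]\label{def:adm}
A compact set $\cK$ of pairs $(v,F)\in\R^d\times\R^d$ with $v_1\neq0$ is admissible if, on a neighborhood of $\cK$, there are smooth unit vectors $\xi_j(v)\perp v$ and smooth functions $\Gamma_j(v,F)>0$, $1\leq j\leq J$, such that
$$
F=\sum_{j=1}^J\Gamma_j(v,F)\,\re m(\xi_j(v)).
$$
\end{definition}

\begin{lemma}[\textbf{Linear algebra}]\label{lem:alg}
\hfill
\begin{enumerate}
\item[(a)] If $U_1\neq0$ and the hypothesis of Theorem \ref{thm:drift} holds, then $\{(U,\ff)\}$ is admissible for some $\ff\in\R^d$.
\item[(b)] Let $d=3$ and let $m$ be given by \eqref{eq:ipm}. A compact set is admissible if each of its elements satisfies $v_1v_3\neq0$ and $F=-s_1e_3-s_2v/v_3$ for some $s_1,s_2>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take unit vectors $\xi_1,\dots,\xi_d\perp U$ such that the $\re m(\xi_j)$ form a basis, and let $\ff$ be the sum of this basis. Let $\xi_j(v)$ be the normalized projection of $\xi_j$ onto $v^\perp$. Let $\Gamma_j$ be the coordinates of $F$ in the basis $\re m(\xi_j(v))$.

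(b) Put $e=v\times e_3/|v\times e_3|$ and $e'=v\times e/|v|$. Then $c=e'\cdot e_3\neq0$, and
$$
m(e\cos t+e'\sin t)=-e_3+\tfrac c2\,e'+\tfrac c2\,(e\sin2t-e'\cos2t).
$$
The values $t=0,\frac\pi4,\frac\pi2,\frac{3\pi}4$ give our four vectors $\xi_j(v)$. Their images are the vertices of a square in the plane $\{F\cdot v=-v_3\}$, which misses the origin. Two opposite vertices are $m(e)=-e_3$ and $m(e')=-v_3v/|v|^2$. So each $F$ in the statement lies in the interior of the cone over the square, and is a combination of the four vertices with positive coefficients. Since the vertices span $\R^3$, these coefficients extend smoothly to nearby pairs. A partition of unity in $(v,F)$ completes the proof.
\end{proof}

\begin{lemma}[\textbf{Screens}]\label{lem:screens}
Given $J\in\mathbb N$ and $0<c_0\leq1$, there are smooth $\Z^d$-periodic functions $\zeta_1,\dots,\zeta_J$ and a constant $c>0$ with the following properties.
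\begin{enumerate}
\item[(a)] The supports lie in a periodic, locally finite family of disjoint closed boxes with sides less than $1$. Each box meets the support of only one $\zeta_j$.
\item[(b)] Let $X:[-1/c_0,1/c_0]\to\R^d$ be a $C^1$ curve with $c_0\leq|\dot X_1|\leq|\dot X|\leq1/c_0$. Then $\int\zeta_j^2(X(t))\,dt\geq c$ for every $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $x=(x_1,x')$. Let $\beta(x')$ be smooth, periodic, equal to $1$ on $[-\frac13,\frac13]^{d-1}$ and supported in $[-\frac25,\frac25]^{d-1}+\Z^{d-1}$. For $1\leq j\leq J$ and $e\in\{0,\frac12\}^{d-1}$ choose nonzero periodic bumps $\beta_{j,e}(x_1)$, supported in disjoint closed subintervals of $(0,c_0^2/12)$ modulo $1$. Set
$$
\zeta_j(x)=\sum_e\beta_{j,e}(x_1)\,\beta(x'-e).
$$
Then (a) holds. A curve as in (b) crosses a whole strip $\{0\leq x_1-n\leq c_0^2/12\}$ with $n\in\Z$, and it moves by at most $1/12$ while doing so. For some $e$, the point $X'-e$ at the moment of entry lies in $[-\frac14,\frac14]^{d-1}+\Z^{d-1}$. Hence $\beta(X'-e)=1$ during the crossing, and the integral is at least $c_0\int_0^1\beta_{j,e}^2$.
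\end{proof}

The last two lemmas are needed only for Theorem \ref{thm:main}. In both, $d=3$ and $m$ is the IPM symbol.

\begin{lemma}[\textbf{Small forced solutions}]\label{lem:small}
There is $\epsilon_0>0$ such that, whenever $\|V\|_{H^5}+\|F\|_{H^5}\leq\epsilon_0$, the equation
\begin{equation}\label{eq:small}
\Lambda^\gamma\Theta+\nabla\cdot\big(\Theta(T\Theta+V)+F\big)=0
\end{equation}
has a unique small mean-zero solution $\Theta=\cS(V,F)$ in $H^4(\T^3)$. It satisfies $\|\Theta\|_{H^4}\lesssim\|F\|_{H^5}$ and $\|\Theta\|_{C^1}+\|T\Theta\|_{C^1}\leq1$. In addition,
\begin{gather*}
\|\cS(V,F)-\cS(V',F')\|_{H^3}\lesssim\|V-V'\|_{H^5}+\|F-F'\|_{H^5},\\
\|\cS(0,F)+\Lambda^{-\gamma}\nabla\cdot F\|_{H^3}\lesssim\|F\|_{H^5}^2.
\end{gather*}
If $V$ and $F$ do not depend on $x_2$, neither does $\Theta$.
\end{lemma}
\begin{proof}
For $k=3,4$ the usual commutator estimate gives
$$
|\langle\nabla\cdot(fv),f\rangle_{H^k}|\lesssim\big(\|v\|_{H^4}+\|\nabla\cdot v\|_{H^4}\big)\|f\|_{H^k}^2 .
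$$
Also $\langle\Lambda^\gamma f,f\rangle_{H^k}\geq\|f\|_{H^k}^2$ when $f$ has zero mean. So for small $\epsilon_0$, the $H^4$ product of the left side of \eqref{eq:small} with $\Theta$ is nonnegative on the sphere $\|\Theta\|_{H^4}=C\|F\|_{H^5}$. Brouwer's theorem gives Galerkin solutions in the corresponding ball, and a weak limit of these solves \eqref{eq:small}.

The difference $f=\Theta-\Theta'$ of two solutions obeys
$$
\Lambda^\gamma f+\nabla\cdot\big(f(T\Theta+V)\big)+Tf\cdot\nabla\Theta'+\nabla\cdot\big(\Theta'(V-V')+F-F'\big)=0.
$$
Pairing with $f$ in $H^3$ yields the Lipschitz bound and uniqueness, and uniqueness implies the statement about $x_2$. The quadratic bound follows from $\|T\Theta\cdot\nabla\Theta\|_{H^3}\lesssim\|\Theta\|_{H^4}^2$.
\end{proof}

We next find a downward flux that generates, on its own support, a velocity which is nowhere horizontal and nowhere vertical.

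\begin{lemma}[\textbf{The seed}]\label{lem:seed}
There is a smooth function $g_0\geq0$ of $(x_1,x_3)\in\T^2$, not identically zero and supported in four disjoint closed rectangles, such that $v=T\Lambda^{-\gamma}\partial_3(g_0^2)$ satisfies $v_1v_3\neq0$ on these rectangles.
\end{lemma}
\begin{proof}
We first work on $\R^2$, with variables $(x,z)=(x_1,x_3)$ and dual variables $(\xi,\zeta)$. The maps sending $g=g_0^2$ to $v_1$ and to $v_3$ have symbols
$$
\frac{i\xi\zeta^2}{(\xi^2+\zeta^2)^{1+\gamma/2}}\qquad\text{and}\qquad\frac{-i\xi^2\zeta}{(\xi^2+\zeta^2)^{1+\gamma/2}} .
$$
Away from the origin their kernels are nonzero multiples of $\partial_x\partial_z^2(x^2+z^2)^{\gamma/2}$ and $\partial_x^2\partial_z(x^2+z^2)^{\gamma/2}$. Until the last step $g$ is even in $z$, so $v_3$ is odd in $z$.

\emph{One thin rectangle.} Let $G$ and $H$ be squares of smooth nonnegative even functions supported in $[-1,1]$, with $\int G=1$, $H'<0$ on $(0,1)$ and $H''(0)<0$. Put $G_r(x)=r^{-1}G(x/r)$ and $g=G_r(x)H(z)$. We let $r\to0$ and consider only $|x|\leq r$, so that $\hat G(r\xi)e^{i\xi x}\to1$ boundedly and locally uniformly in $\xi$.

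The first symbol is integrable and odd in $\xi$. By dominated convergence, $v_1\to0$ uniformly. For the second symbol, write
$$
\xi^2(\xi^2+\zeta^2)^{-1-\gamma/2}=|\xi|^{-\gamma}-n(\xi,\zeta).
$$
Here $n\geq0$, and $\int n\,d\xi$ is a finite positive multiple of $|\zeta|^{1-\gamma}$ because $0<\gamma<1$. Dominated convergence, applied to $\partial_zv_3$, gives
$$
v_3(x,z)=-k_r(x)H'(z)+E(z)+o(|z|)
$$
uniformly, where $k_r=|\partial_x|^{-\gamma}G_r\gtrsim r^{\gamma-1}$ and $E$ is a positive multiple of $|\partial_z|^{1-\gamma}H'$. The function $E$ is smooth and odd. For $z>1$ it is a positive multiple of $\int H(z')(z-z')^{\gamma-3}dz'$, so $E(1)>0$.

Thus $E$ is positive on some interval $[z_0,1]$ with $z_0<1$, and there $-k_rH'\geq0$. On $[0,z_0]$ we have $-H'\gtrsim z$, while $k_r\to\infty$. It follows that $v_3/z\geq c_1>0$ for $|x|\leq r$ and $0<|z|\leq1$, with $c_1$ independent of the small number $r$.

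\emph{Two rectangles.} Now take $g=(G_r(x)+G_r(x-L))H(z)$ with $L$ large. On the line $z=0$ the first kernel is a nonzero multiple of $\sgn(x)|x|^{\gamma-3}$. So each rectangle induces on the other a velocity with $|v_1|\simeq L^{\gamma-3}$ and $|v_3|\lesssim L^{\gamma-4}|z|$, uniformly in $r$. Fix $L$ large and then $r$ small. On both rectangles we then have $v_1\neq0$ and $v_3/z\geq c_1/2$.

\emph{Removing the line $z=0$.} Multiply $g$ by $\beta(z/h)^2$, where $\beta\geq0$ is smooth and even, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. The Fourier transform of the change in $g$ is bounded by $C\langle\xi\rangle^{-4}h\langle h\zeta\rangle^{-2}$. The symbols giving $v_1$ and $\partial_zv_3$ are bounded by $\langle\xi\rangle^2|\zeta|^{-\gamma}$. So these two functions change by $O(h^\gamma)$. For small $h$ we conclude that $v_1v_3\neq0$ on the four rectangles that remain after $\{|z|<h\}$ is deleted.

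\emph{Periodization.} The periodization of $g(N\,\cdot)$ has velocity $N^{1-\gamma}\sum_{n\in\Z^2}v(N(\cdot+n))$. Since $v$ decays with the power $\gamma-3<-2$, the terms with $n\neq0$ add up to $O(N^{\gamma-3})$ on the rescaled rectangles. It suffices to take $N$ large.
\end{proof}

\section{Convex Integration Scheme}\label{sec:scheme}

We construct solutions of the relaxed equation
\begin{equation}\label{eq:relaxed}
\cN(\theta_q)+\nabla\cdot(M_q+R_q)=0,\qquad u_q=U+T\theta_q .
\end{equation}
Here $R_q$ is an error, and $M_q$ is an explicit \emph{reserve} of flux pointing in an admissible direction. At each step, waves take over the error together with one portion of the reserve. Three difficulties arise.

First, the phases must be constant along streamlines. The flux that can be produced at a point therefore depends on the velocity there, and we must remain near an admissible set.

Second, waves with different directions cannot overlap without creating a large error. In the time dependent theory they are separated in time, and a slower correction carries the error to the times at which each wave is active. We take this idea from the gluing of Isett \cite{I}, the temporal correctors of Cheskidov and Luo \cite{CL}, and above all the Newton step of Giri and Radu \cite{GiR}. Our correction carries the error along streamlines to the screens of Lemma \ref{lem:screens}. The correction, the amplitudes and the phases depend on one another. We determine them by finitely many Picard iterations, in the spirit of K\"all\'en \cite{K}.

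Third, when $U=0$ there is no background flow. For IPM the available fluxes do not span $\R^3$ where $u_3=0$, and this set is never empty because $u_3$ has zero mean. We therefore confine the waves to four boxes and solve the equation exactly outside them by Lemma \ref{lem:small}. To start, we take the small solution driven by the flux of Lemma \ref{lem:seed} and replace that flux by a single large wave. The profile of this wave is nearly one-signed, so that $u_3$ keeps its sign.

We now fix the data for the two theorems.

\medskip
\noindent\texttt{Case I (Theorem \ref{thm:main}):} We may take $d=3$, since for functions of $(x_1,x_2,x_d)$ the equation reduces to the three dimensional one. Let $D_0$ be the set of $x\in\T^3$ such that $(x_1,x_3)$ lies in one of the rectangles of Lemma \ref{lem:seed}. Put
$$
F_*=-\kappa g_0^2e_3,\qquad\Theta_*=\cS(0,F_*),\qquad u_*=T\Theta_* .
$$
By Lemma \ref{lem:small}, $u_*=\kappa T\Lambda^{-\gamma}\partial_3(g_0^2)+O(\kappa^2)$ and $u_{*,2}=0$. Fix $\kappa>0$ so small that $\|F_*\|_{H^5}\leq\epsilon_0/2$ and $u_{*,1}u_{*,3}\neq0$ on $D_0$.

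For small $d_0>0$, let $\cU$ be obtained from $D_0$ by moving each side of each rectangle outward by $2d_0$. We choose $d_0$ so that the four closed components of $\cU$ are disjoint and $u_{*,1}u_{*,3}\neq0$ on $\cU$. Define $D_n$ for $1\leq n\leq\infty$ in the same way, using the distance $d_0(1-2^{-n})$. Choose cutoffs $\chi_n(x_1,x_3)$ that equal $1$ on $D_n$, are supported in $D_{n+1}$, and satisfy $\|\nabla^k\chi_n\|\lesssim_k2^{nk}$.

Set $a_*=-\sgn(u_{*,3})\sqrt\kappa\,g_0$, which is smooth. Choose $h\in C^\infty(\T)$ with
$$
\int h=0,\qquad\int h^2=1,\qquad\|a_*\|\min h\geq-\tfrac12\min_{\cU}|u_{*,3}| .
$$
A narrow positive bump, with its mean removed and then normalized, has these properties. For $x\in\cU$ and $y\in\T$, the vector $v(x,y)=u_*(x)-a_*(x)h(y)e_3$ has $v_2=0$, and $v_1,v_3$ have the same signs as $u_{*,1},u_{*,3}$. Take $0<\varsigma<\min|v_1/v_3|$ and define the locally constant field
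$$
\ff=\big(-\varsigma\sgn(u_{*,1}u_{*,3}),\,0,\,-1\big)\quad\text{on }\cU .
$$
Then $\ff=-(1-s)e_3-sv/v_3$ with $s=\varsigma|v_3/v_1|\in(0,1)$. By Lemma \ref{lem:alg}(b), the set $\cK$ of all pairs $(v(x,y),\ff(x))$ is admissible.

\medskip
\noindent\texttt{Case II (Theorem \ref{thm:drift}):} Relabel the coordinates so that $U_1\neq0$, and take $\cK=\{(U,\ff)\}$ from Lemma \ref{lem:alg}(a). Put $D_n=\cU=\T^d$ and $\chi_n=1$.

\medskip
In both cases, fix $r_0,c_0>0$ such that on the closed $2r_0$-neighborhood of $\cK$ the functions of Definition \ref{def:adm} are defined and $c_0\leq|v_1|\leq|v|\leq1/c_0$. Fix the corresponding screens from Lemma \ref{lem:screens}.

\section{Inductive Proposition and Proofs of the Theorems}\label{sec:ind}

Since $\alpha<\min\{1/3,1-\gamma\}$, we can choose $\sigma$ with
$$
\max\Big\{1,\frac{\gamma}{2(1-\gamma)}\Big\}<\sigma<\frac{1-\alpha}{2\alpha}.
$$
For $b>1$ close enough to $1$, the five numbers
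\begin{equation}\label{eq:five}
b-1,\quad(b-1)(\sigma-b),\quad\tfrac b2+(1-\gamma)\big(\tfrac b2+\sigma\big)-b^2,\quad\tfrac32-b^2,\quad\tfrac{1-\alpha}2-\sigma\alpha
\end{equation}
are positive. Fix such a $b$, and fix $\epsilon>0$ so that $10\epsilon$ is smaller than all of them. The last parameter is a small number $\delta_0>0$. Define
\begin{equation}\label{eq:seq}
\delta_q=\delta_0^{\,b^q},\qquad\eta_q=\delta_q^{\,\epsilon},\qquad\Omega_q=\delta_0^{-2/(1-\gamma)}\delta_q^{-\sigma},\qquad M_q=\sum_{j>q}\delta_j\chi_{5j-1}^2\,\ff .
\end{equation}

The approximate solutions are built from smooth vector fields $Z_0,Z_1,\dots$ by
$$
\theta_q=\Theta_q+W_q,\qquad W_q=\sum_{j=0}^q\nabla\cdot Z_j .
$$
In Case II we put $\Theta_q=0$. In Case I the function $\Theta_q$ absorbs the nonlocal tails of $W_q$. For $q\geq-1$ we set $\Theta_q=\cS(V_q,F_q)$, where
\begin{equation}\label{eq:tails}
V_q=\sum_{j=0}^q(1-\chi_{5j+1})\,T\nabla\cdot Z_j,\qquad F_q=F_*+M_0+\sum_{j=0}^q(1-\chi_{5j+1})\,\Lambda^\gamma Z_j .
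\end{equation}

\begin{proposition}\label{prop:ind}
If $\delta_0$ is small enough, there are smooth fields $Z_q$ and bounded fields $R_q$ such that for all $q\geq0$:
\begin{enumerate}
\item\label{i:Z} $\supp Z_q\subset D_{5q}$ and $\|Z_q\|\leq\eta_q^2\delta_{q+1}$;
\item\label{i:R} equation \eqref{eq:relaxed} holds, $\supp R_q\subset D_{5q+3}$, and $\|R_q\|\leq\eta_q\delta_{q+1}$;
\item\label{i:grad} $\|\nabla\theta_q\|+\|\nabla u_q\|\leq\Omega_q$;
\item\label{i:inc} if $q\geq1$, then $\|\theta_q-\theta_{q-1}\|+\|u_q-u_{q-1}\|\leq\eta_q^{-1}\delta_q^{1/2}$;
\item\label{i:adm} on $\cU$ the pair $(u_q,\ff)$ is within distance $r_0$ of $\cK$, and $\|\theta_q\|+\|u_q\|$ is bounded independently of $q$ and $\delta_0$.
\end{enumerate}
In Case I, $\sup_q\|\Theta_q-\Theta_*\|_{H^3}\to0$ as $\delta_0\to0$. In Case II, $Z_0=\eta_0^3\delta_1\sin(2\pi x_1)e_1$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:drift} using Proposition \ref{prop:ind}]
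We interpolate between items \ref{i:grad} and \ref{i:inc} and use the last number in \eqref{eq:five}. This gives
$$
\|\theta_q-\theta_{q-1}\|_{C^\alpha}+\|u_q-u_{q-1}\|_{C^\alpha}\lesssim\big(\eta_q^{-1}\delta_q^{1/2}\big)^{1-\alpha}\Omega_q^\alpha\leq C(\delta_0)\,\delta_q^{9\epsilon}.
$$
So $(\theta_q,u_q)$ converges in $C^\alpha$ to a pair $(\theta,u)$, where $\theta$ has zero mean and $u=U+T\theta$. Since $M_q+R_q\to0$ uniformly, $\theta$ is a weak solution.

It remains to see that $\theta\neq0$ when $\delta_0$ is small. In Case I,
$$
\int\theta\,\Theta_*=\lim_{q\to\infty}\int\Theta_q\Theta_*-\sum_{q\geq0}\int Z_q\cdot\nabla\Theta_* .
$$
As $\delta_0\to0$ this tends to $\|\Theta_*\|_{L^2}^2>0$. In Case II, $\int\theta\cos2\pi x_1=\pi\eta_0^3\delta_1+O(\delta_2)$, and $\delta_2\leq\eta_0^{10}\delta_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
With $r_\ell=(\theta u)_\ell-\theta_\ell u_\ell$, mollifying the equation gives
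\begin{equation}\label{eq:moll}
u_\ell\cdot\nabla\theta_\ell+\Lambda^\gamma\theta_\ell=-\nabla\cdot r_\ell .
\end{equation}
Since $T$ is bounded on $L^2$ and commutes with translations, $\omega_u\lesssim\omega_\theta$.

(a) We may assume $\alpha<1$. Suppose that $\omega_\theta(\ell)\lesssim\ell^s$, which holds with $s=\alpha$. Test \eqref{eq:moll} with $\theta_\ell$ and use Lemma \ref{lem:cet} to get
$$
\|\Lambda^{\gamma/2}\theta_\ell\|_{L^2}^2\leq\|r_\ell\|_{L^1}\|\nabla\theta_\ell\|\lesssim\ell^{2s+\alpha-1}.
$$
If $2s+\alpha>1$, it follows that $\theta=0$. This covers $\alpha>1/3$.

Suppose instead that $\alpha>1-\gamma$. The same estimate bounds the sum of $|\hat\theta(\xi)|^2$ over a dyadic shell $|\xi|\simeq1/\ell$ by $C\ell^{2s+\alpha+\gamma-1}$. So we may replace $s$ by $\min\{s+\frac12(\alpha+\gamma-1),\frac12\}$. After finitely many steps $s=1/2$, and then $2s+\alpha>1$.

(b) Here $\omega_\theta(\ell)^2=o(\ell)$, so $\|\nabla\cdot r_\ell\|_{L^1}\to0$ by Lemma \ref{lem:cet}. Test \eqref{eq:moll} with $\arctan\theta_\ell$. The transport term vanishes, and we obtain
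$$
\|\Lambda^{\gamma/2}\arctan\theta_\ell\|_{L^2}^2\leq\int\arctan(\theta_\ell)\,\Lambda^\gamma\theta_\ell\longrightarrow0.
$$
The inequality holds because $\arctan$ is increasing and $1$-Lipschitz. For $\gamma<2$ one sees this from the representation of $\Lambda^\gamma$ by a positive kernel, and for $\gamma=2$ from the chain rule. Hence $\arctan\theta$ is constant and $\theta=0$.
\end{proof}

\section{Proof of Proposition \ref{prop:ind}}\label{sec:proof}

\subsection{Parameters}
Constants in this section may depend on the data of Section \ref{sec:scheme} and on $\sigma,b,\epsilon$. They never depend on $q$ or $\delta_0$. For any fixed $C$, once $\delta_0$ is small we have
\begin{equation}\label{eq:absorb}
C^{q+1}\log(1/\delta_q)\leq\eta_q^{-1/2}\qquad\text{for all }q\geq0.
\end{equation}
We reduce $\delta_0$ in this way finitely many times.

In the step from $q$ to $q+1$ we abbreviate $\delta=\delta_{q+1}$, $\eta=\eta_q$, $\Omega=\Omega_q$ and $\chi=\chi_{5q+4}$, and we put
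\begin{equation}\label{eq:scales}
\ell=\frac{\eta\,\delta^{1/2}}{\Omega},\qquad\frac1\tau=\Big\lceil\frac{\Omega}{\eta^3}\Big\rceil,\qquad\lambda=\frac{\eta\,\Omega_{q+1}}{\delta^{1/2}} .
\end{equation}
These are the mollification length, the spacing of the screens, and the frequency of the waves. The choice of $\ell$ follows \cite{BDSV}. The notation $\cO$ of Definition \ref{def:O} always refers to this $\ell$. From \eqref{eq:five} and \eqref{eq:absorb},
\begin{equation}\label{eq:order}
\ell\leq\eta\tau,\qquad\lambda\ell\geq\eta^{-1},\qquad\Omega\leq\eta\,\Omega_{q+1},\qquad\|\nabla^k\chi\|\lesssim_k\eta^{-k}.
\end{equation}
Moreover $\lambda\leq\eta^{-C}$. So the right side in Lemma \ref{lem:micro} is $O((\lambda\ell)^{-1})$, and by \eqref{eq:standard} operators of order zero map $\cO(A)$ to $\cO(A/\eta)$.

We call a vector field \emph{negligible} if it is $O(\eta^3\delta_{q+2})$. We write $f\equiv g$ if $f-g$ is the divergence of a negligible field. Since $2b<5/2$, a negligible field is bounded by $\eta_{q+1}^2\delta_{q+2}$. Any field bounded by a constant times one of
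\begin{equation}\label{eq:negl}
\ell,\qquad\frac{\delta\tau}{\eta},\qquad\delta^{1/2}\ell^{1-\gamma},\qquad\frac{\delta^{1/2}}{\tau\lambda},\qquad\frac{\delta}{\ell\lambda}
\end{equation}
is negligible. Indeed, the first two are at most $\delta_q^{3/2}$. The third is at most $\delta_q^{\,b/2+(1-\gamma)(b/2+\sigma)}$. The last two are bounded by a constant times
$$
\eta^{-4}\,\delta\,\Omega_q/\Omega_{q+1}=\eta^{-4}\,\delta_{q+2}\,\delta_q^{(b-1)(\sigma-b)} .
$$
In each case \eqref{eq:five} gives the claim.

\subsection{Localization of the Error}
The next lemma allows us to ignore the support of the error while we construct $Z_q$.

\begin{lemma}[\textbf{Exterior correction}]\label{lem:ext}
Suppose that $Z_0,\dots,Z_q$ satisfy item \ref{i:Z}. In Case I the function $\Theta_q$ is well defined and
\begin{equation}\label{eq:dTheta}
\|\Theta_q-\Theta_{q-1}\|_{H^3}\leq C^{q+1}\eta_q^2\delta_{q+1}.
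\end{equation}
In either case, let $\theta'=\Theta_{q-1}+W_q$. Suppose that $\theta'$ and $T\theta'$ are bounded by a constant, and that
$$
\cN(\theta')+\nabla\cdot(M_q+R')=0\qquad\text{with}\qquad\|R'\|\leq\eta_q^2\delta_{q+1}.
$$
Then item \ref{i:R} holds at level $q$.
\end{lemma}
\begin{proof}
In Case II take $R_q=R'$. In Case I the supports of $Z_j$ and $1-\chi_{5j+1}$ are at distance at least $c\,2^{-5j}$. By the kernel bounds, the $j$-th terms in \eqref{eq:tails} have $H^5$ norm at most $C^{j+1}\|Z_j\|$. The sum of these norms and $\|M_0\|_{H^5}$ tends to $0$ with $\delta_0$. So Lemma \ref{lem:small} applies and gives \eqref{eq:dTheta}. It also gives $\sup_q\|\Theta_q-\Theta_*\|_{H^3}\to0$ as $\delta_0\to0$.

Let $f=\cN(\theta_q)+\nabla\cdot M_q$. By \eqref{eq:crude} and \eqref{eq:dTheta}, $f=-\nabla\cdot R''$ with $\|R''\|\leq C^{q+1}\eta_q^2\delta_{q+1}$. On the other hand, subtracting the equation \eqref{eq:small} for $\Theta_q$ gives
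$$
f=\nabla\cdot\Big(\Theta_q(TW_q-V_q)+W_qT\theta_q+\sum_{j\leq q}\chi_{5j+1}\Lambda^\gamma Z_j-F_*-(M_0-M_q)\Big).
$$
The field in parentheses is supported in $D_{5q+2}$. Put $\tilde\chi=\chi_{5q+2}$. Then
$$
f=\tilde\chi f=-\nabla\cdot(\tilde\chi R'')+\nabla\tilde\chi\cdot R'',
$$
and $\nabla\tilde\chi\cdot R''$ has zero integral over each of the four boxes that make up $D_{5q+3}$.

A bounded function $g$ with zero integral on a box is the divergence of a field that is supported in the box and bounded by $C\|g\|$. To see this, let $g^{(i)}$ be the average of $g$ in the first $i$ variables, and let the $i$-th component be the primitive of $g^{(i-1)}-g^{(i)}$ in $x_i$ that vanishes on the faces. We obtain $f=-\nabla\cdot R_q$ with $\supp R_q\subset D_{5q+3}$ and $\|R_q\|\leq C^{q+1}\eta_q^2\delta_{q+1}$. Now use \eqref{eq:absorb}.
\end{proof}

\subsection{The Base Case}
In Case II take $Z_0$ as in the proposition. Then $\cN(\theta_0)$ is the divergence of a field of size $O(\eta_0^3\delta_1)$, and $\nabla\cdot M_0=0$. All the items follow.

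In Case I let $\mu=\lceil\delta_0^{-2/(1-\gamma)}\rceil$, let $h_1$ be the mean-zero primitive of $h$, and put
$$
Z_0=\mu^{-1}a_*\,h_1(\mu x_2)\,e_2,\qquad\text{so that}\qquad W_0=a_*\,h(\mu x_2).
$$
Recall that $a_*$ does not depend on $x_2$. We have $|m(\xi)+e_3|\leq|\xi_3|/|\xi_2|$, so summing absolutely convergent Fourier series gives
\begin{gather*}
TW_0=-W_0e_3+O(\mu^{-1}),\qquad\|\nabla W_0\|+\|\nabla TW_0\|\lesssim\mu,\\
\|Z_0\|+\|\sA Z_0\|\lesssim\mu^{-1},\qquad\|\Lambda^\gamma Z_0\|\lesssim\mu^{\gamma-1}.
\end{gather*}
The function $\Theta_{-1}$ satisfies $\cN(\Theta_{-1})+\nabla\cdot(F_*+M_0)=0$ and does not depend on $x_2$. Hence $v=T\Theta_{-1}$ has $v_2=0$, and $v\cdot\nabla Z_0=O(\mu^{-1})$. Furthermore,
$$
W_0TW_0=F_*+\big(h^2(\mu x_2)-1\big)F_*+O(\mu^{-1}).
$$
The divergence of the middle term is $(h^2(\mu x_2)-1)\nabla\cdot F_*$. Because $\int h^2=1$, this is $\partial_2$ of a function of size $O(\mu^{-1})$. So \eqref{eq:expand} gives
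$$
\cN(\Theta_{-1}+W_0)+\nabla\cdot(M_0+R')=0,\qquad\|R'\|\lesssim\mu^{\gamma-1}\leq\delta_0^2 .
$$
Since $\delta_0^2\ll\eta_0^2\delta_1$, item \ref{i:Z} holds and Lemma \ref{lem:ext} gives item \ref{i:R}. Item \ref{i:grad} holds because $\mu\ll\Omega_0$. Finally, $u_0=u_*-a_*h(\mu x_2)e_3+o(1)$ uniformly as $\delta_0\to0$.

In both cases, then, the distance from $(u_0,\ff)$ to $\cK$ on $\cU$ tends to $0$ with $\delta_0$, and $\theta_0,u_0$ stay bounded. Item \ref{i:adm} at every later level will follow from this and item \ref{i:inc}, because $\sum_{q\geq1}\eta_q^{-1}\delta_q^{1/2}\to0$ with $\delta_0$.

\subsection{Mollification}
Assume now that the proposition holds up to level $q$. Let $\bar\theta,\bar u,\bar W,\bar\Theta,\bar R$ be the mollifications of $\theta_q,u_q,W_q,\Theta_q,R_q$ at scale $\ell$. Then
$$
\nabla\bar\theta,\ \nabla\bar u,\ \nabla\bar W=\cO(\Omega),\qquad\bar R=\cO(\eta\delta),
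$$
and $\chi=1$ on the supports of $\bar W$ and $\bar R$. We also have $\bar W-W_q=\nabla\cdot Z^{\mathrm{mol}}$, where
\begin{equation}\label{eq:Zmol}
Z^{\mathrm{mol}}(x)=-\int_0^1\!\!\int y\,\rho_\ell(y)\,W_q(x-sy)\,dy\,ds=O(\ell).
\end{equation}

By Lemma \ref{lem:cet}, the commutator $r_\ell=(\theta_qu_q)_\ell-\bar\theta\bar u$ is $\cO(\Omega^2\ell^2)=\cO(\eta^2\delta)$. Near points where $\chi\neq1$ we have $\theta_q=\Theta_q$, so $|r_\ell|\lesssim\Omega\ell^2\leq\ell$ at such points. Mollifying $M_q$ changes it by $O(\ell)$, and $M_q=M_{q+1}+\delta\chi^2\ff$. Therefore \eqref{eq:relaxed} implies
\begin{equation}\label{eq:target}
\cN(\bar\theta)+\nabla\cdot\big(M_{q+1}+\delta\chi^2G_0\big)\equiv0,\qquad G_0:=\ff+\frac{\bar R+r_\ell}{\delta}=\ff+\cO(\eta).
\end{equation}
The goal is an increment that adds $\nabla\cdot(\delta\chi^2G_0)$ to $\cN$, up to a negligible error.

\subsection{Construction of the Correction and the Phases}\label{sec:newton}
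Call $G$ a \emph{trial flux} if it is a vector field defined near $D_\infty$ with $G=\ff+\cO(\eta)$. We associate several objects with each trial flux. Constructing them shrinks the domain of definition by $O(\tau)$. We will repeat the construction a bounded number of times starting from $\cU$, so all fields remain defined on a fixed neighborhood of $D_\infty$. By item \ref{i:adm}, the pair $(\bar u,G)$ is within distance $2r_0$ of $\cK$ there.

\medskip
\noindent\texttt{Transport to the screens:} Put $g_j=\Gamma_j(\bar u,G)$ and $\mm_j=\re m(\xi_j(\bar u))$. Then
$$
G=\sum_jg_j\mm_j,\qquad g_j\gtrsim1,\qquad g_j,\mm_j=\cO(1),\qquad\nabla\mm_j=\cO(\Omega).
$$
Let $X_t$ be the flow of $\tau\bar u$. For $|t|\lesssim1$, Gr\"onwall's inequality applied to the differentiated flow equation gives $\nabla X_t=I+\cO(\tau\Omega)$. So composition with $X_t$ preserves the classes $\cO(A)$.

From now on $\zeta_j$ denotes the rescaled screen $\zeta_j(x/\tau)$, which is a function on $\T^d$ because $1/\tau$ is an integer. Fix a smooth compactly supported $k\geq0$ with $k=1$ on $[-1/c_0,1/c_0]$. By Lemma \ref{lem:screens}, the function
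$$
n_j=\int k(t)\,\zeta_j^2\circ X_t\,dt
$$
satisfies $n_j\gtrsim1$ and $n_j=\cO(1)$. Let $H_{j,t}=(g_j/n_j)\,(\zeta_j^2\circ X_t)$ and define
\begin{equation}\label{eq:as}
a_j^2=\int k(t)\,(g_j/n_j)\circ X_{-t}\,dt,\qquad s_j=\tau\int k(t)\int_0^tH_{j,t}\circ X_{-t'}\,dt'\,dt ,
\end{equation}
with $a_j>0$. For any function $H$ we have $\tau\bar u\cdot\nabla(H\circ X_{-t})=-\partial_t(H\circ X_{-t})$. Hence
\begin{equation}\label{eq:move}
\bar u\cdot\nabla s_j=\int k(t)\big(H_{j,t}-H_{j,t}\circ X_{-t}\big)\,dt=g_j-\zeta_j^2a_j^2 .
\end{equation}
The same identity, after an integration by parts in $t$, bounds $\bar u\cdot\nabla a_j^2$. Altogether,
\begin{equation}\label{eq:abounds}
a_j\gtrsim1,\qquad a_j=\cO(1),\qquad\bar u\cdot\nabla a_j=\cO(1/\tau),\qquad s_j=\cO(\tau).
\end{equation}
The correction is defined by
$$
S=\sum_js_j\mm_j,\qquad\vartheta=\nabla\cdot(\delta\chi^2S),\qquad v=\bar u+T\vartheta .
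$$
By \eqref{eq:scales}, $\vartheta=\cO(\delta\tau/\ell)=\cO(\eta\Omega\ell)$. Therefore
\begin{equation}\label{eq:vbounds}
\vartheta,\ T\vartheta=\cO(\Omega\ell),\qquad\nabla v=\cO(\Omega).
\end{equation}

\medskip
\noindent\texttt{Phases:} Let $Q$ be one of the rescaled boxes of Lemma \ref{lem:screens} lying in the domain. Suppose it belongs to $\zeta_j$. Let $x_Q$ be its center, and put $v_Q=\bar u(x_Q)$ and $\xi_Q=\xi_j(v_Q)$. Let $\Xi(t,y')$ be the image of the point $x_Q+(0,y')$ under the time $t$ flow of $v$.

On any ball $B(x_Q,C\tau)$ we have $v=v_Q+\cO(\tau\Omega)$, by \eqref{eq:vbounds} and $\ell\leq\tau$. So for $|t|+|y'|\lesssim\tau$, the matrix $\nabla_{t,y'}\Xi$ differs by $\cO(\tau\Omega)$ from the constant matrix with columns $v_Q,e_2,\dots,e_d$. That matrix is uniformly invertible, since $|(v_Q)_1|\geq c_0$. Thus $\Xi$ provides coordinates on $B(x_Q,C\tau)$.

Define $\phi_Q(\Xi(t,y'))=\xi_Q\cdot(0,y')$. For the constant flow $v_Q$ this function would be $\xi_Q\cdot(x-x_Q)$, because $\xi_Q\perp v_Q$. Consequently,
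\begin{equation}\label{eq:phase}
v\cdot\nabla\phi_Q=0,\qquad\nabla\phi_Q=\xi_Q+\cO(\tau\Omega),\qquad\re m(\nabla\phi_Q)-\mm_j=\cO(\tau\Omega).
\end{equation}
The boxes are separated by distances $\gtrsim\tau\gg\ell$. We write $\phi$ for the function that equals $\phi_Q$ on the $\ell$-neighborhood of each $Q$.

\medskip
\noindent\texttt{The defect:} Define
\begin{equation}\label{eq:defect}
\begin{split}
\cE(G)={}&\sum_js_j\,\bar u\cdot\nabla\mm_j-S\cdot\nabla\bar u+\nabla\bar W\,\sA(\chi^2S)+(\nabla\cdot S)\,T\vartheta\\
&+\sum_j\zeta_j^2a_j^2\big(\re m(\nabla\phi)-\mm_j\big).
\end{split}
\end{equation}

\begin{lemma}[\textbf{Contraction}]\label{lem:contract}
For every trial flux, $\cE(G)=\cO(\eta^2)$. If two trial fluxes satisfy $G-G'=\cO(A)$, then $\cE(G)-\cE(G')=\cO(\eta^2A)$.
\end{lemma}
\begin{proof}
By \eqref{eq:abounds}, \eqref{eq:vbounds} and \eqref{eq:phase}, the third term of \eqref{eq:defect} is $\cO(\tau\Omega/\eta)$ and the others are $\cO(\tau\Omega)$. Since $\tau\Omega\leq\eta^3$, the first claim follows.

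For the second claim, mark the objects associated with $G'$ by a prime. We have $g_j-g_j'=\cO(A)$. The formulas \eqref{eq:as} are linear in $g_j$, and $X_t$ and $n_j$ do not depend on $G$. Hence
$$
a_j^2-a_j'^{\,2}=\cO(A),\qquad s_j-s_j'=\cO(\tau A),\qquad v-v'=T(\vartheta-\vartheta')=\cO(\Omega\ell A).
$$
The difference of the phases vanishes on the plane $\{x_1=(x_Q)_1\}$ and satisfies
$$
v\cdot\nabla(\phi_Q-\phi_Q')=(v'-v)\cdot\nabla\phi_Q' .
$$
Integrating in $t$ in the coordinates $\Xi$ gives $\phi_Q-\phi_Q'=\cO(\tau\Omega\ell A)$. Therefore $\nabla\phi_Q-\nabla\phi_Q'=\cO(\tau\Omega A)$. Taking the difference of \eqref{eq:defect} one factor at a time gives the result.
\end{proof}

Starting from $G_0$ in \eqref{eq:target}, define $G_{n+1}=G_0-\cE(G_n)$. By Lemma \ref{lem:contract}, each $G_n$ is a trial flux and $G_{n+1}-G_n=\cO(\eta^{2n+2})$, with constants depending on $n$. We stop at $n=\lceil1/\epsilon\rceil$ and set $G=G_n$. Then
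\begin{equation}\label{eq:picard}
G+\cE(G)=G_0+O(\delta_q^2).
\end{equation}
For the rest of the proof, $a_j,S,\vartheta,v,\phi$ are the objects associated with this $G$.

\subsection{Construction of $w_{q+1}$}
Define
\begin{equation}\label{eq:wave}
a=\delta^{1/2}\chi\sum_j\zeta_ja_j,\qquad Y=\frac{\sqrt2\,a}{\lambda}\,\frac{\nabla\phi}{|\nabla\phi|^2}\,\sin(\lambda\phi),\qquad w_{q+1}=\nabla\cdot Y,
\end{equation}
and
$$
Z_{q+1}=Z^{\mathrm{mol}}+\delta\chi^2S+Y .
$$
We abbreviate $w=w_{q+1}$. Then $W_{q+1}=\bar W+\vartheta+w$.

We have $a=\cO(\delta^{1/2})$ and $w=\sqrt2\,\re(\tilde ae^{i\lambda\phi})$, where $\tilde a=a+\cO(\delta^{1/2}/(\lambda\ell))$. The functions $Y$ and $\nabla w$ have the same form, with amplitudes $\cO(\delta^{1/2}/\lambda)$ and $\cO(\delta^{1/2}\lambda)$. So Lemma \ref{lem:micro} yields
\begin{equation}\label{eq:wbounds}
\begin{gathered}
Tw=\sqrt2\,a\,\re\big(m(\nabla\phi)e^{i\lambda\phi}\big)+O\big(\delta^{1/2}/(\lambda\ell)\big),\\
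\|Y\|+\|\sA Y\|\lesssim\delta^{1/2}/\lambda,\qquad\|\nabla w\|+\|\nabla Tw\|\lesssim\delta^{1/2}\lambda .
\end{gathered}
\end{equation}

\subsection{Proof of Item \ref{i:Z}}
The three parts of $Z_{q+1}$ are supported in $D_{5q+5}$. Their sizes are $O(\ell)$, $O(\delta\tau)$ and $O(\delta^{1/2}/\lambda)$, and $\delta^{1/2}/\lambda\leq\ell$. By \eqref{eq:negl} they are negligible, which gives the required bound.

\subsection{Proof of Item \ref{i:R}}
We apply \eqref{eq:expand} first to the correction and then to the wave.

\medskip
\noindent\texttt{Correction error:} Take $f=\bar\theta$ and $Z=\delta\chi^2S$ in \eqref{eq:expand}. The terms in which a derivative falls on $\chi$ are $O(\delta\tau/\eta)$. So is $\nabla\bar\Theta\,\sA Z$, since $\|\nabla\bar\Theta\|\leq1$. By \eqref{eq:standard},
$$
\|\Lambda^\gamma Z\|\lesssim\delta\tau\ell^{-\gamma}\leq\delta^{1/2}\ell^{1-\gamma}.
$$
These terms are negligible. As $\chi=1$ on the support of $\bar W$, we are left with
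$$
\cN(\bar\theta+\vartheta)-\cN(\bar\theta)\equiv\nabla\cdot\Big(\delta\chi^2\big[\bar u\cdot\nabla S-S\cdot\nabla\bar u+\nabla\bar W\,\sA(\chi^2S)+(\nabla\cdot S)T\vartheta\big]\Big).
$$
By \eqref{eq:move} and \eqref{eq:defect}, the expression in square brackets equals
$$
G+\cE(G)-\sum_j\zeta_j^2a_j^2\re m(\nabla\phi).
$$
The screens have disjoint supports, so $a^2=\delta\chi^2\sum_j\zeta_j^2a_j^2$. Using \eqref{eq:picard}, we conclude that
\begin{equation}\label{eq:corr}
\cN(\bar\theta+\vartheta)-\cN(\bar\theta)\equiv\nabla\cdot\big(\delta\chi^2G_0-a^2\re m(\nabla\phi)\big).
\end{equation}

For the wave we take $f=\bar\theta+\vartheta$ and $Z=Y$ in \eqref{eq:expand}. The velocity of this $f$ is $v$. There are four kinds of terms.

\medskip
\noindent\texttt{Transport error:} We have $v\cdot\nabla\phi=0$, and therefore $|v\cdot\nabla(\nabla\phi)|\lesssim\Omega$. By \eqref{eq:abounds} and \eqref{eq:vbounds},
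$$
|v\cdot\nabla a_j|\leq|\bar u\cdot\nabla a_j|+|T\vartheta|\,|\nabla a_j|\lesssim\tau^{-1}+\Omega\lesssim\tau^{-1}.
$$
Also $|\nabla(\chi\zeta_j)|\lesssim\tau^{-1}$. Hence $\|v\cdot\nabla Y\|\lesssim\delta^{1/2}/(\tau\lambda)$, which is negligible.

\medskip
\noindent\texttt{Nash error:} By \eqref{eq:vbounds} and \eqref{eq:wbounds},
$$
\|Y\cdot\nabla v\|+\|\nabla(\bar\theta+\vartheta)\,\sA Y\|\lesssim\Omega\,\delta^{1/2}/\lambda\leq\delta^{1/2}/(\tau\lambda).
$$

\medskip
\noindent\texttt{Dissipation error:} By \eqref{eq:standard}, $\|\Lambda^\gamma Y\|\lesssim\delta^{1/2}\lambda^{\gamma-1}\leq\delta^{1/2}\ell^{1-\gamma}$.

\medskip
\noindent\texttt{Oscillation error:} Put $p=a^2m(\nabla\phi)$. By \eqref{eq:wbounds},
$$
w\,Tw=\re p+\re\big(pe^{2i\lambda\phi}\big)+O\big(\delta/(\ell\lambda)\big).
$$
Since $p\cdot\nabla\phi=0$, the antisymmetric matrix $B^{jk}=(p^j\partial_k\phi-p^k\partial_j\phi)/|\nabla\phi|^2$ satisfies $B^{jk}\partial_k\phi=p^j$. It follows that
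$$
p^je^{2i\lambda\phi}=\partial_k\Big(\frac{B^{jk}e^{2i\lambda\phi}}{2i\lambda}\Big)+O\big(\delta/(\ell\lambda)\big).
$$
The first term on the right is divergence free. Thus $\nabla\cdot(w\,Tw)\equiv\nabla\cdot\re p$.

\medskip
Together the four estimates give
\begin{equation}\label{eq:waveerr}
\cN(\bar\theta+\vartheta+w)-\cN(\bar\theta+\vartheta)\equiv\nabla\cdot\big(a^2\re m(\nabla\phi)\big).
\end{equation}
Combining \eqref{eq:target}, \eqref{eq:corr} and \eqref{eq:waveerr}, we find $\cN(\bar\theta+\vartheta+w)+\nabla\cdot M_{q+1}\equiv0$.

The function $\theta'=\Theta_q+W_{q+1}$ differs from $\bar\theta+\vartheta+w$ by $\psi=\Theta_q-\bar\Theta$, and $\|\psi\|+\|T\psi\|\lesssim\ell$. Moreover $\theta'$ and $T\theta'$ are bounded, by item \ref{i:adm} at level $q$ together with \eqref{eq:vbounds} and \eqref{eq:wbounds}. So \eqref{eq:crude} gives $\cN(\theta')+\nabla\cdot M_{q+1}\equiv0$. Lemma \ref{lem:ext} now proves item \ref{i:R} at level $q+1$.

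\subsection{Proof of Items \ref{i:grad}, \ref{i:inc} and \ref{i:adm}}
We have
$$
\theta_{q+1}-\theta_q=(\Theta_{q+1}-\Theta_q)+(\bar W-W_q)+\vartheta+w .
$$
We bound each term together with its image under $T$. The first is $O(\delta_{q+2})$ in $C^1$, by \eqref{eq:dTheta} and \eqref{eq:absorb}. The second and third are $O(\Omega\ell)$ with gradients $O(\Omega)$, by item \ref{i:grad} at level $q$ and \eqref{eq:vbounds}. The last is $O(\delta^{1/2})$ with gradient $O(\delta^{1/2}\lambda)$, by \eqref{eq:wbounds}. Using \eqref{eq:scales} and \eqref{eq:order}, we obtain
$$
\|\theta_{q+1}-\theta_q\|+\|u_{q+1}-u_q\|\lesssim\delta_{q+1}^{1/2},\qquad\|\nabla\theta_{q+1}\|+\|\nabla u_{q+1}\|\lesssim\eta_q\,\Omega_{q+1}.
$$
For small $\delta_0$ these imply items \ref{i:inc} and \ref{i:grad}. Item \ref{i:adm} follows as explained at the end of the base case. This completes the induction and the proof of Proposition \ref{prop:ind}. \qed

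\end{document}
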